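\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\G}{\mathbb G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Finite energy solutions to supercritical Lane-Emden equations]{Existence and multiplicity of finite energy solutions to supercritical Lane-Emden equations in arbitrary domains}
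\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the problem
\[
-\Delta u=|u|^{p-1}u+\mu\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,
\]
in a bounded domain of $\R^N$, $N\ge3$. Let $p>\frac{N+2}{N-2}$ and let $\mu$ be any finite measure with bounded Green potential. We prove that there are infinitely many solutions in the energy space $H^1_0(\Omega)\cap L^{p+1}(\Omega)$. In fact, those which are unbounded in every ball form a dense subset of $L^1(\Omega)$. For $\mu=0$ there are also nontrivial solutions with compact support. Thus Pohozaev's nonexistence theorem fails in the energy space for every supercritical exponent, and this range of exponents is optimal. For $p>\frac N{N-2}$ we also determine all finite measures for which there is a solution in $L^p(\Omega)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

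Let $\Omega\subset\R^N$, $N\ge3$, be a bounded domain. This paper is concerned with the problem
\begin{equation}\label{P}
\left\{\begin{aligned}-\Delta u&=|u|^{p-1}u+\mu&&\text{in }\Omega,\\ u&=0&&\text{on }\partial\Omega,\end{aligned}\right.
\end{equation}
where $p>1$ and $\mu$ is a finite signed measure. It is the case $s=1$, $p=q$, $\mu=\nu$, $u=v$ of the Lane-Emden system
\begin{equation}\label{S}
(-\Delta)^su=|v|^{p-1}v+\mu,\qquad(-\Delta)^sv=|u|^{q-1}u+\nu .
\end{equation}
Bhakta and Nguyen \cite{BN} constructed the minimal positive solution of \eqref{S} for small positive measures. They found a second solution when $1<p,q<\frac{N+s}{N-s}$ and the data are small in $L^r$, $r>\frac N{2s}$. For positive solutions a restriction on the size of the data is necessary \cite{BP2}. We ask what remains of existence and multiplicity when the exponent and the datum are both large, and solutions may change sign.

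The known results depend on the position of $p$ with respect to $p_S:=\frac{N+2}{N-2}$. For $p<p_S$, problem \eqref{P} has infinitely many solutions if $\mu=0$ \cite{AR}, and also for every $\mu\in L^2$ if $p<\frac N{N-2}$ \cite{BL}. See \cite{LL,MoP} for recent work on subcritical problems without symmetry, and \cite{MW,O} for the recently announced proofs of the classical and fractional Lane-Emden conjectures, which concern the subcritical range of \eqref{S}.

For $p\ge p_S$ and $\mu=0$, Pohozaev \cite{Po} proved that a smooth star-shaped domain carries no nontrivial bounded solution. The natural class of solutions is however that of the critical points of
\[
I(u)=\frac12\int_\Omega|\nabla u|^2dx-\frac1{p+1}\int_\Omega|u|^{p+1}dx,
\]
which is a $C^1$ functional on $X(\Omega):=H^1_0(\Omega)\cap L^{p+1}(\Omega)$. When $p=p_S$ these critical points are bounded \cite{BK}, so Pohozaev's theorem applies to them. When $p>p_S$, we are not aware of any earlier result deciding whether $I$ has a nontrivial critical point in a ball.

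The closest results concern singular solutions. Pacard \cite{P1}, Mazzeo and Pacard \cite{MaP}, and Chen and Lin \cite{CL} constructed positive distributional solutions with prescribed singular sets. Their singularities are modelled on a dimension in which $p$ is subcritical, and have infinite energy. Singular solutions of finite energy are known for special nonzero data. They are modelled on $c|x|^{-2/(p-1)}$, see \cite{BV,Re}. In the opposite direction, Pacard \cite{P2} proved partial regularity for positive finite energy solutions which are also stationary under domain variations.

We show that in the whole supercritical range neither the shape of the domain nor the size of the datum is an obstruction to existence in the energy space. Oddness of the nonlinearity plays no role either. Put $g(t):=|t|^{p-1}t$ and consider
\begin{equation}\label{Pf}
-\Delta u=f(x,u)\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega .
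\end{equation}
We assume that $f$ is measurable in $x$, that $f(\cdot,0)$ is bounded, and that
\begin{gather}
|f(x,t)-f(x,t')|\le C_0(1+|t|+|t'|)^{p-1}|t-t'|,\label{f1}\\
\lim_{|t|\to\infty}f(x,t)/g(t)=1\quad\text{uniformly in }x.\label{f2}
\end{gather}

\begin{definition}(Finite energy solution)
A function $u\in X(\Omega)$ is a finite energy solution of \eqref{Pf} if $\int_\Omega\nabla u\cdot\nabla\phi\,dx=\int_\Omega f(x,u)\phi\,dx$ for all $\phi\in X(\Omega)$. By density, it is enough to test with $\phi\in C_c^\infty(\Omega)$.
\end{definition}

\begin{theorem}(Finite energy solutions)\label{main}
Let $\Omega\subset\R^N$ be any bounded domain, $N\ge3$, $p>\frac{N+2}{N-2}$, and let $f$ be as above.

(i) Problem \eqref{Pf} has infinitely many finite energy solutions. More precisely, the finite energy solutions which are essentially unbounded in every ball of $\Omega$ form a dense subset of $L^1(\Omega)$.

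(ii) If $f(\cdot,0)=0$, the finite energy solutions with compact support in $\Omega$ also form a dense subset of $L^1(\Omega)$.
\end{theorem}

Let $\G$ be the Green operator of $-\Delta$ in $\Omega$. If $\G[|\mu|]$ is bounded, then $\G[\mu]\in H^1_0\cap L^\infty$. The choice $f(x,t)=g(t+\G[\mu](x))$ gives the following.

\begin{corollary}\label{cor}
Let $p>\frac{N+2}{N-2}$ and let $\mu$ be a finite measure with $\G[|\mu|]\in L^\infty(\Omega)$, for instance $\mu\in L^r(\Omega)$ with $r>\frac N2$. Then \eqref{P} has infinitely many solutions in $X(\Omega)$. In particular, $I$ has infinitely many critical points in every bounded domain.
\end{corollary}

\begin{remark}
(a) The range of $p$ in Theorem \ref{main} is optimal. For $p\le p_S$, finite energy solutions are locally bounded \cite{BK}, and (ii) is excluded by unique continuation \cite{JK}.

(b) Part (i) is a counterpart, for a scalar equation, of Rivi\`ere's everywhere discontinuous harmonic maps \cite{Ri}.

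(c) By (ii), both $-\Delta u=|u|^{p-1}u$ and $-\Delta u+u=|u|^{p-1}u$ have nontrivial compactly supported solutions in $H^1(\R^N)\cap L^{p+1}(\R^N)$ for every $p>p_S$. For linear equations with a suitably chosen potential in $L^r$, $r<\frac N2$, compactly supported solutions were found by Koch and Tataru \cite{KT}.
\end{remark}

For general measures one cannot expect finite energy. We say that $u\in L^p(\Omega)$ is a weak solution of \eqref{P} if $u=\G[g(u)+\mu]$. Let $C_{2,p'}$ be the Bessel capacity, where $p'=\frac p{p-1}$.

\begin{theorem}(General measures)\label{meas}
Let $\Omega$ be smooth, $p>\frac N{N-2}$, and let $\mu$ be a finite signed measure. Then \eqref{P} has a weak solution if and only if $|\mu|(E)=0$ for every Borel set $E$ with $C_{2,p'}(E)=0$. In that case the weak solutions are dense in $L^1(\Omega)$.
\end{theorem}

Our constructions do not preserve the sign. We make no claim about positive solutions, nor about \eqref{S} with $s<1$ or $p\ne q$.

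Let us outline the proof of Theorem \ref{main}. Under the scaling of the equation, a configuration of size $r$ has energy of order $r^d$, and $d>0$ exactly when $p>p_S$. We first convert an arbitrary bounded error in the equation into countably many small, almost radial charges, which we call poles. The main point is then to replace one pole of radius $1$ by poles of radii $r_j$ with $\sum r_j^d\le\frac12$. Iteration gives an exact solution of finite energy.

If a pole is continued inwards as a radial solution, it oscillates faster and faster. Cutting off this wave has a cost which does not tend to zero with the radius. Instead we continue it as a nonradial wave, whose phase is the $m$-capacitary potential of a flat disc, with $m=2\frac{p+1}{p-1}$. The waves arriving on the two faces of the disc fit together. Hence only a neighbourhood of the rim has to be cut out, and the cost of this can be made arbitrarily small.

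The repeated insertion of singularities is in the spirit of \cite{P1,Ri} and of convex integration \cite{DS}. The expansion of modulated waves goes back to Whitham \cite{W} and Luke \cite{Lu}. Phases defined on a double cover are familiar from disclinations in stripe patterns \cite{Ne}.

Section 2 contains two preliminary lemmas. Section 3 converts errors into poles, and Section 4 constructs the wave. Theorem \ref{main} is proved in Section 5. Section 6, which is independent of Sections 2--5, contains the proof of Theorem \ref{meas}.

\smallskip
{\bf Notations:} We write $B_r=B(0,r)$, and $\Gamma$ is the fundamental solution of $-\Delta$. We fix a radial function $0\le\varphi\in C_c^\infty(B_1)$ with $\int\varphi=1$. We set $\cE(v)=\int(|\nabla v|^2+|v|^{p+1})dx$ and
\[
\alpha=\frac2{p-1},\qquad m=2\alpha+2,\qquad d=N-m,\qquad\beta=N-2-\alpha=d+\alpha,\qquad\kappa=\frac d\beta .
\]
In Sections 2--5 we assume $p>p_S$, so that $d>0$ and $0<\kappa<1$. Unless otherwise stated, $c,C,c_i,C_i$ depend only on $N,p,C_0$. The relation $A\asymp B$ means $cB\le A\le CB$.

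\section{Estimates on radial solutions and on a capacitary potential}

Put $\sigma=\frac d{m-1}$ and $a=\alpha(1+\sigma)$, so that $N-2=2a+\sigma$. For a radial function $w=w(r)$ define
\[
H(w):=(w'(1)+aw(1))^2-a(a+\sigma)w(1)^2 .
\]
Since $\Gamma'(1)=-(2a+\sigma)\Gamma(1)$, we have
\begin{equation}\label{HG}
H(\Gamma)=\sigma(a+\sigma)\Gamma(1)^2>0 .
\end{equation}

\begin{lemma}\label{ode}
Let $c_0>0$. Let $w$ be the radial solution of $\Delta w+g(w)=0$ with Cauchy data satisfying $|w(1)|+|w'(1)|\le1$ and $H(w)\ge c_0$. Then $w$ exists on $(0,1]$ and
\begin{equation}\label{wb}
|w(r)|\le Cr^{-\alpha(1+\sigma)},\qquad|w'(r)|\le Cr^{-(\alpha+1)(1+\sigma)} .
\end{equation}
For every $R_1\le R_0$ the interval $[R_1/2,R_1]$ contains a zero $R$ of $w$, and $|w'(R)|\asymp R^{-(\alpha+1)(1+\sigma)}$. The number $R_0>0$ and the constants depend only on $N,p,c_0$.
\end{lemma}

\begin{proof}
We use the classical substitution $w=r^{-a}y(\xi)$, $\xi=r^{-\sigma}/\sigma\ge1/\sigma$. It gives
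\[
y''+g(y)=a(a+\sigma)(\sigma\xi)^{-2}y .
\]
The function $E=y'^2+\frac2{p+1}|y|^{p+1}-a(a+\sigma)(\sigma\xi)^{-2}y^2$ satisfies $c_0\le E(1/\sigma)\le C$ and
\[
0\le E'=2a(a+\sigma)\sigma^{-2}\xi^{-3}y^2\le C\xi^{-3}(1+E).
\]
Thus $c_0\le E\le C$, and $y,y'$ are bounded on $[1/\sigma,\infty)$. This proves \eqref{wb} and the estimate at a zero.

If the assertion on the location of zeros failed, a sequence of such functions $y$ would keep their sign on longer and longer intervals moving to infinity. Their translates would subconverge to a solution of $y''+g(y)=0$ on $\R$ with positive energy and constant sign. No such solution exists.
\end{proof}

Let $\Delta_m\Phi=\operatorname{div}(|\nabla\Phi|^{m-2}\nabla\Phi)$, and note that $2<m<N$. We use the standard properties of $m$-harmonic functions: the comparison principle, Harnack's inequality and Wiener's criterion \cite{HKM}, Hopf's lemma \cite{V}, and interior and boundary H\"older estimates for the gradient \cite{Li,T}. By Schauder theory, such functions are smooth where their gradient does not vanish.

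For $0<b<\frac14$ let $K=\{x_N=0,\ |x|\le b\}$ and $\Sigma=\{x_N=0,\ |x|=b\}$. Let $\Phi$ be the $m$-harmonic function in $B_1\setminus K$ with $\Phi=0$ on $K$ and $\Phi=1$ on $\partial B_1$. Flat $(N-1)$-dimensional discs have positive $m$-capacity, so Wiener's criterion gives $\Phi\in C(\overline B_1)$. Moreover $\Phi$ is even in $x_N$, and $0<\Phi<1$ in $B_1\setminus K$.

\begin{lemma}\label{cap}
(i) $\Phi$ is smooth and has nonvanishing gradient in $\overline B_1\setminus K$. Near each point of $K\setminus\Sigma$, the function $\sgn(x_N)\Phi$ is smooth and $m$-harmonic, with nonvanishing gradient.

(ii) There are $\nu\in(\frac{m-2}{m-1},1)$ and $C_b$ such that $|\nabla\Phi(x)|\le C_b\dist(x,\Sigma)^{\nu-1}$.

(iii) $\max_{\partial B_1}|\nabla\Phi|/\min_{\partial B_1}|\nabla\Phi|\to1$ as $b\to0$.
\end{lemma}

\begin{proof}
(i) We argue as in \cite{Le}. By Hopf's lemma, $\Phi(x)\le1-c_b(1-|x|)$. For $t<1$ close to $1$, comparison in $B_t\setminus K$ gives $\Phi(x)\le(1-c_b(1-t))\Phi(x/t)$. Letting $t\to1$ we obtain $x\cdot\nabla\Phi\ge c_b\Phi>0$ outside $K$. Near $K\setminus\Sigma$, the function $\sgn(x_N)\Phi$ is the odd reflection of an $m$-harmonic function, hence is $m$-harmonic. Its gradient does not vanish on $K\setminus\Sigma$, by Hopf's lemma.

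(ii) Write $x=(x',x_N)$ and $(|x'|-b,x_N)=(r\cos\phi,r\sin\phi)$, $|\phi|\le\pi$. Let $\nu_0=\frac{m-2}{m-1}$, $\nu=\nu_0+\eps^2$ and $\psi=r^\nu(1-\eps\phi^2)$. The direction of $\nabla\psi$ differs from that of $\nabla r$ by $O(\eps)$, and the mixed entry of $D^2\psi$ in the polar frame is $O(\eps r^{\nu-2})$. Hence, for $|\phi|<\pi$ and $r<b/2$,
\[
|\nabla\psi|^{2-m}\Delta_m\psi=r^{\nu-2}\big[(m-1)\nu(\nu-\nu_0)(1-\eps\phi^2)-2\eps+O(\eps^2)+O(r/b)\big].
\]
For small $\eps$ and $r_0$, $\psi$ is therefore a positive supersolution in $\{r<r_0\}\setminus K$. Comparison gives $\Phi\le C_br^\nu$. Now apply the interior gradient estimate in $B(x,r/2)$, to $\Phi$ or to $\sgn(x_N)\Phi$.

(iii) Let $\Psi_b=1-\Phi$. For a unit vector $e$ and $b<t<1$, let $x^t$ be the reflection of $x$ in $\{x\cdot e=t\}$. Comparison in the cap $B_1\cap\{x\cdot e>t\}$, with the reflection of $K$ removed, gives $\Psi_b(x)\le\Psi_b(x^t)$ in the cap.

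By Harnack's inequality, the maximum principle and the gradient estimates, every sequence $b\to0$ has a subsequence along which $\Psi_b/\Psi_b(e_1/2)$ converges in $C^1_{loc}(\overline B_1\setminus\{0\})$. The limit satisfies the reflection inequality for all $e$ and all $t>0$, so it is radial. It is thus a positive multiple of $|x|^{-\sigma}-1$, and (iii) follows.
\end{proof}

\section{Construction of approximate solutions}

For $0<\eta\le1$, let $\cF_\eta$ be the class of nonlinearities satisfying \eqref{f1} and
\[
|f(x,t)-g(t)|\le\eta(1+|t|^p).
\]
For $0<r\le1$ and either choice of sign, the rescaling
\begin{equation}\label{resc}
\tilde u(y)=\pm r^\alpha u(x_0+ry),\qquad\tilde f(y,t)=\pm r^{\alpha+2}f(x_0+ry,\pm r^{-\alpha}t)
\end{equation}
maps solutions to solutions and preserves $\cF_\eta$. Moreover $\cE(u)=r^d\cE(\tilde u)$ and $\|u\|_{L^1}=r^{N-\alpha}\|\tilde u\|_{L^1}$.

Let $\cK$ be the set of pairs $(w,t)$, with $w$ radial and $0\le t\le1$, such that
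\[
-\Delta w=g(w)+t\varphi\quad\text{and}\quad|w|+|\nabla w|\le1\quad\text{in }\overline B_4,\qquad H(w)\ge c_0 .
\]
The constant $c_0>0$ will be fixed in Proposition \ref{clean}.

\begin{definition}(Poles)
We say that $u$ has an \emph{$h$-pole} of radius $r\le1$ at $x_0$ if, for one of the rescalings \eqref{resc} and some $(w,t)\in\cK$,
\[
-\Delta\tilde u=\tilde f(y,\tilde u)+t\varphi\quad\text{and}\quad|\tilde u-w|\le h\quad\text{in }B_4 .
\]
The \emph{charge} of the pole is the function $\pm tr^{-\alpha-2}\varphi((\cdot-x_0)/r)$. Its $L^1$ norm is at most $r^\beta\le r^d$.

A function $u\in L^p_{loc}(\Omega)$ is an \emph{$h$-approximate solution} in $\Omega$ if the distribution $-\Delta u-f(x,u)$ is the sum of the charges of at most countably many $h$-poles, whose balls $B(x_j,4r_j)\subset\Omega$ are disjoint and satisfy $\sum r_j^d<\infty$. We call $\sum r_j^d$ the \emph{weight} of $u$.
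\end{definition}

We measure errors against a variable length scale. Let $\rho\ge0$ be $1$-Lipschitz on $\R^N$ and put $\cO=\{\rho>0\}$. For a bounded function $e$ with compact support in $\cO$, set
\[
\vartheta(x)=\rho(x)^{\alpha+2}\|e\|_{L^\infty(B(x,\rho(x)/2))},\qquad S(e,\rho)=\sup_\cO\vartheta,\qquad D(e,\rho)=\int_\cO\vartheta^\kappa\rho^{-m}dx .
\]
Both $S$ and $D$ are subadditive in $e$. Under \eqref{resc}, with $\rho$ rescaled as a length and $e$ as $f$, $S$ is invariant and $D$ scales like $\cE$.

If $y\in B(x,\rho(x)/2)$, then $\frac23\rho(y)\le\rho(x)\le2\rho(y)$. Hence, if $\rho_-\le\rho\le\rho_+$ on $\supp e$, then
\begin{equation}\label{SD}
S(e,\rho)\le C\rho_+^{\alpha+2}\|e\|_\infty,\qquad D(e,\rho)\le C\big(\rho_+^{\alpha+2}\|e\|_\infty\big)^\kappa\rho_-^{-m}\,|\supp e+B_{\rho_+}| .
\end{equation}

\begin{proposition}\label{clean}
There are $c_0,\ell_0,C>0$ with the following property. Let $f\in\cF_\eta$, and let $\rho:\R^N\to[0,1]$ be $1$-Lipschitz with compact support in $\Omega$. Let $u\in C^1(\Omega)$ be such that $e:=\Delta u+f(x,u)$ is bounded and compactly supported in $\cO$. Write $S=S(e,\rho)$, $D=D(e,\rho)$, and assume
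\begin{equation}\label{adapt}
\rho^\alpha|u|+\rho^{\alpha+1}|\nabla u|\le2,\qquad S\le1 .
\end{equation}
Then for each $\ell\in(0,\ell_0]$ there is $v\in X(\cO)$ such that $u+v$ is an $h$-approximate solution in $\Omega$, with
\begin{equation}\label{acc}
h=C(S\ell^N)^{1-\kappa}(\ell+S)+C\eta .
\end{equation}
The balls of its poles lie in $\cO$, and their radii satisfy
\begin{equation}\label{weight}
\sum r_j^d+\cE(v)\le C\ell^{-N(1-\kappa)}D,\qquad\sum r_j^{N-\alpha}+\|v\|_{L^1}\le C\|\rho\|_\infty^{\alpha+2}S^{1-\kappa}D .
\end{equation}
\end{proposition}

\begin{proof}
We may assume $e\not\equiv0$. We shall fix small numbers $s,\delta\in(0,\frac1{10})$, and then $\ell_0$. Until they are fixed, all constants are independent of $s,\delta,\ell$.

\smallskip
{\bf Step 1:} \emph{A slowly varying majorant.} For $x,y\in\cO$ put
\[
k(x,y)=\Big(\frac{\rho(x)\rho(y)}{(\rho(x)+\rho(y)+|x-y|)^2}\Big)^{N+1},\qquad\theta(x)^\kappa=\int_\cO k(x,y)\vartheta(y)^\kappa\rho(y)^{-N}dy .
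\]
The kernel is symmetric, and $\int_\cO k(x,y)\rho(y)^{-j}dy\le C\rho(x)^{N-j}$ for $0\le j\le N$. Also $\vartheta(y)\ge c\rho(x)^{\alpha+2}|e(x)|$ when $|y-x|\le\rho(x)/4$, for a.e.\ $x$. Therefore
\begin{equation}\label{theta}
0<\theta\le CS,\qquad\int_\cO\theta^\kappa\rho^{-m}dx\le CD,\qquad|e|\le C\theta\rho^{-\alpha-2}.
\end{equation}
Moreover $\theta(x')\asymp\theta(x)$ if $|x'-x|\le\rho(x)/2$.

\smallskip
{\bf Step 2:} \emph{Cells and charges.} Choose a maximal family of disjoint balls $B(x_i,\ell\rho_i)$, where $x_i\in\cO$ and $\rho_i=\rho(x_i)$. The tripled balls cover $\cO$. So there is a measurable partition $\{Q_i\}$ of $\cO$ with $B(x_i,\ell\rho_i)\subset Q_i\subset B(x_i,3\ell\rho_i)$. Put $\theta_i=\theta(x_i)$ and
\[
x_i^\pm=x_i\pm\tfrac12\ell\rho_ie_1,\qquad q_i=\theta_i\ell^N\rho_i^\beta,\qquad r_i=(q_i/\delta)^{1/\beta}.
\]
Since $\beta<N$, we have $r_i/(\ell\rho_i)\to0$ uniformly as $\ell\to0$. Define
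\[
P_i(x)=q_i\sum_\pm(r_i+|x-x_i^\pm|)^{2-N},\qquad Y=(\ell\rho_i)^{-2}P_i+\delta^{1-p}P_i^p\quad\text{on }Q_i .
\]
Note that $\delta^{1-p}P_i^p\asymp q_ir_i^{-N}\sum_\pm(1+|x-x_i^\pm|/r_i)^{-(N-2)p}$ and that $(N-2)p>N$. Direct integration gives
\begin{equation}\label{Y}
Y\ge c\,\theta\rho^{-\alpha-2},\qquad\int_{Q_i}Y\,dx\le Cq_i,\qquad\Gamma*(Y\one_{Q_i})\le CP_i\quad\text{in }\R^N .
\end{equation}

Let $\|F\|_*=\|F/Y\|_{L^\infty(\cO)}$. By \eqref{theta} and \eqref{Y}, $\|e\|_*\le C_1$. There is $C_2\ge2$ such that $|\int_{Q_i}F|\le C_2q_i$ whenever $\|F\|_*\le2C_1$. For such $F$ define
\[
c_i^\pm=\frac12\int_{Q_i}F\,dx\pm C_2q_i,\qquad\varphi_i^\pm=r_i^{-N}\varphi\Big(\frac{\cdot-x_i^\pm}{r_i}\Big),\qquad F_i=F\one_{Q_i}-\sum_\pm c_i^\pm\varphi_i^\pm .
\]
Then $q_i\le|c_i^\pm|\le Cq_i$, $\int F_i=0$ and $|F_i|\le CY\one_{Q_i}$.

Let $\chi_i$ be a standard cutoff supported in $B(x_i,s\rho_i)$ and equal to $1$ in $B(x_i,s\rho_i/2)$. Set
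\[
v_i=\chi_i\,(\Gamma*F_i),\qquad v=v(F)=\sum_iv_i,\qquad\cR_i=\Delta v_i+F_i,\qquad\cR(F)=\sum_i\cR_i .
\]
These sums are locally finite in $\cO$.

Let $x\in Q_i$. For $j\ne i$ we have $P_j(x)\le C\int_{Q_j}(\theta\rho^{-\alpha-2})(y)|x-y|^{2-N}dy$. If $\chi_j(x)\ne0$, then $Q_j\subset B(x,2s\rho(x))$. Hence
\begin{equation}\label{v}
\sum_j|v_j|\le C\big(P_i+s^2\theta_i\rho_i^{-\alpha}\big)\quad\text{in }Q_i .
\end{equation}
Since $F_j$ has mean zero, $|\nabla^n\Gamma*F_j|\le Cq_j\ell\rho_j(s\rho_j)^{1-N-n}$ on $\supp\nabla\chi_j$ for $n=0,1$. So $|\cR_j|\le C(\ell/s)q_j(s\rho_j)^{-N}\one_{B(x_j,s\rho_j)}$, and
\begin{equation}\label{R}
\sum_j|\cR_j|\le C(\ell/s)\theta\rho^{-\alpha-2}\le C(\ell/s)Y .
\end{equation}
The maps $v$ and $\cR$ are affine in $F$. The bounds \eqref{v} and \eqref{R} also hold for $v(F)-v(F')$ and $\cR(F)-\cR(F')$, with the additional factor $\|F-F'\|_*$.

\smallskip
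{\bf Step 3:} \emph{The fixed point.} Consider
\[
T(F)=e+\cR(F)+f(x,u+v(F))-f(x,u).
\]
By \eqref{f1}, \eqref{adapt} and \eqref{v}, the Lipschitz constant of $f(x,\cdot)$ on the relevant range is at most $C(\rho_i^{-2}+P_i^{p-1})$ for $x\in Q_i$. By Young's inequality and \eqref{Y},
\[
(\rho_i^{-2}+P_i^{p-1})(P_i+s^2\theta_i\rho_i^{-\alpha})\le C(\ell^2+s^2+\delta^{p-1})Y\quad\text{in }Q_i .
\]
Hence, for $s,\delta$ and then $\ell_0$ small, $T$ is a contraction of the ball $\|F\|_*\le2C_1$ into itself. Let $F$ be its fixed point.

We have $\sum|\Delta v_i|\le CY$ and $|v|^p\le CY$. Since $q_i=\delta r_i^\beta$ and $r_i\le\rho_i\le1$, it follows from \eqref{Y} and \eqref{v} that
\[
\int_\cO\Big(1+\sum_j|v_j|\Big)Y\,dx\le C\sum_iq_ir_i^{-\alpha}\le C\sum_ir_i^d\le C\delta^{-\kappa}\ell^{-N(1-\kappa)}\int_\cO\theta^\kappa\rho^{-m}dx .
\]
The partial sums of $\sum v_i$ have compact support in $\cO$. Integrating by parts in them, we obtain $v\in X(\cO)$ and the first estimate in \eqref{weight}. The second one follows from
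\[
\sum_ir_i^{N-\alpha}+\|v\|_{L^1}\le\frac C\delta\sum_iq_i\rho_i^2\le\frac C\delta\int_\cO\theta\rho^{-\alpha}dx
\]
and \eqref{theta}. The series $\sum\Delta v_i$ converges in $L^1(\R^N)$. So $F=T(F)$ gives
\[
-\Delta(u+v)=f(x,u+v)-\sum_{i,\pm}c_i^\pm\varphi_i^\pm\quad\text{in }\mathcal D'(\Omega).
\]

\smallskip
{\bf Step 4:} \emph{Each $x_i^\pm$ is an $h$-pole.} Let $\tilde u(y)=\mp r_i^\alpha(u+v)(x_i^\pm+r_iy)$, and put
\[
L=\frac{\ell\rho_i}{4r_i},\qquad\tau=\Big(\frac{r_i}{\rho_i}\Big)^\alpha=\Big(\frac{\theta_i\ell^N}\delta\Big)^{1-\kappa},\qquad Z(y)=\delta(1+|y|)^{2-N}+\tau .
\]
Then $L\to\infty$ and $\tau\to0$ uniformly as $\ell\to0$, and $\tau^{p-1}L^2\le\ell^2$. In $B_L$ we have $-\Delta\tilde u=\tilde f(y,\tilde u)+t\varphi$ with $\delta\le t\le C\delta$. By \eqref{v}, $|\tilde u|\le C_3Z$ there. Since $r_i^{\alpha+2}\le\tau^p$, we also have $|\tilde f(y,\tilde u)-g(\tilde u)|\le C\eta Z^p$. Finally, by \eqref{adapt} and \eqref{v}, the constant $b=\mp r_i^\alpha u(x_i^\pm)$ satisfies
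\[
|b|\le C\tau,\qquad|\tilde u-b|\le C\tau(\ell+\theta_i)\quad\text{on }\partial B_L .
\]

Let $\G_L$ be the Green operator of $B_L$. Since $(N-2)p>N$,
\[
\G_L[Z^p]\le C(\delta^{p-1}+\ell^2)Z,\qquad\G_L[Z^{p-1}]\le C(\delta^{p-1}+\ell^2).
\]
Enlarge $C_3$ so that $|b+\G_L[t\varphi]|\le C_3Z$. For $\delta$ and $\ell_0$ small, the map $w\mapsto b+\G_L[g(w)+t\varphi]$ preserves the set $\{|w|\le2C_3Z\}$ and contracts the uniform distance by the factor $\frac12$. Its fixed point $w$ is radial. The map moves $\tilde u$ by at most $C\tau(\ell+\theta_i)+C\eta$. Hence
\[
\|\tilde u-w\|_\infty\le C\tau(\ell+\theta_i)+C\eta,
\]
which gives \eqref{acc}.

For $\ell_0$ small in terms of $\delta$, both $w-t\Gamma*\varphi$ and its Laplacian are $O(\delta^p)$ in $B_8$. Thus $\|w-t\Gamma*\varphi\|_{C^1(\overline B_4)}\le C\delta^p$. As $\Gamma*\varphi=\Gamma$ outside $B_1$, \eqref{HG} gives $H(w)\ge c\delta^2$ for small $\delta$. We fix such a $\delta$ and set $c_0=c\delta^2$. Then $(w,t)\in\cK$.
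\end{proof}

\section{Construction of an oscillating core}

\subsection{Modulated waves}
Let $J=[-\frac12,\frac12]$. Let $W$ be the even solution of $W''+g(W)=0$ on $\R$ which is positive inside $J$ and vanishes at $\pm\frac12$. It satisfies $W(\xi+1)=-W(\xi)$.

\begin{lemma}\label{wkb}
Let $\Phi$ be as in Lemma \ref{cap}, $0<\gamma<b/2$ and $n\in\N$. Put
\[
E_\gamma=\{x\in\overline B_1:\dist(x,\Sigma)\ge\gamma\}.
\]
For all large $\lambda\in\N+\frac12$ there is $U\in W^{2,\infty}(E_\gamma)$ such that
\begin{gather*}
|U|\le C(\lambda|\nabla\Phi|)^\alpha,\qquad|\nabla U|\le C(\lambda|\nabla\Phi|)^{\alpha+1},\qquad\|\Delta U+g(U)\|_\infty=O(\lambda^{\alpha+2-n}),\\
U=0\ \text{ on }\partial B_1,\qquad\big\|\partial_rU-(\lambda|\nabla\Phi|)^{\alpha+1}W'(\lambda)\big\|_{C^2(\partial B_1)}=O(\lambda^\alpha).
\end{gather*}
Here $C=C(N,p)$, while the constants in $O(\cdot)$ may depend on $b,\gamma,n$.
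\end{lemma}

\begin{proof}
{\bf Step 1:} \emph{The double cover.} Slit two copies of $E_\gamma$ along $K$ and glue them crosswise. This gives a smooth compact manifold $\cM$ with boundary, locally isometric to $E_\gamma$. Let $\iota$ be the isometry which exchanges the sheets. Let $\Phi_0$ be equal to $\Phi$ on one sheet and to $-\Phi$ on the other. By Lemma \ref{cap}(i), $\Phi_0$ is smooth on $\cM$ and
\[
\nabla\Phi_0\ne0,\qquad\Delta_m\Phi_0=0,\qquad\Phi_0\circ\iota=-\Phi_0 .
\]
The linearization $\mathcal A$ of $\Delta_m$ at $\Phi_0$ is a uniformly elliptic operator in divergence form, with smooth coefficients and no lower order terms. So its Dirichlet problem is uniquely solvable in $C^\infty(\cM)$.

\smallskip
{\bf Step 2:} \emph{The profiles.} Let
\[
\mathcal V=\{v\in C^2(J):v(\pm\tfrac12)=0,\ v'(\tfrac12)+v'(-\tfrac12)=0\}.
\]
We extend $v\in\mathcal V$ to $\R$ by $v(\xi+1)=-v(\xi)$. The extension belongs to $W^{2,\infty}(\R)$. The linear map $v\mapsto v/W$ is bounded from $\mathcal V$ to $C(J)$. Hence $v\mapsto g(v)=W^p(v/W)^p$ is a $C^\infty$ map from a neighbourhood of $W$ in $\mathcal V$ to $C(J)$, for any $p>1$.

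Let $\mathcal Lv=v''+pW^{p-1}v$. The kernel of $\mathcal L$ is spanned by the odd function $W'$ and the even function $\alpha W+\xi W'$. Neither vanishes at $\frac12$, so the Dirichlet problem for $\mathcal L$ on $J$ is uniquely solvable. If $v(\pm\frac12)=0$, then
\[
\int_JW'\mathcal Lv\,d\xi=W'(\tfrac12)\big(v'(\tfrac12)+v'(-\tfrac12)\big).
\]
Consequently
\begin{equation}\label{iso}
(v,z)\mapsto\mathcal Lv+zW'\quad\text{is an isomorphism from }\mathcal V\times\R\text{ onto }C(J).
\end{equation}

\smallskip
{\bf Step 3:} \emph{The expansion.} Put $\eps=1/\lambda$. We look for
\[
U(x)=\lambda^\alpha A(x)\,v(x,\lambda\Psi(x)),\qquad A=|\nabla\Psi|^\alpha,
\]
where $\Psi\in C^\infty(\cM)$ and $v\in C^\infty(\cM;\mathcal V)$ are polynomials in $\eps$ with constant terms $\Phi_0$ and $W$. We require
\begin{equation}\label{sym}
\Psi=\Phi_0\ \text{ on }\partial\cM,\qquad\Psi\circ\iota=-\Psi,\qquad v(\iota x,-\xi)=v(x,\xi).
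\end{equation}
Since $A|\nabla\Psi|^2=A^p$ and $A^2=|\nabla\Psi|^{m-2}$, we have $\Delta U+g(U)=\lambda^{\alpha+2}A^p\cN(x,\lambda\Psi(x))$ a.e., where
\[
\cN=v_{\xi\xi}+g(v)+\eps A^{-p-1}(\Delta_m\Psi)v_\xi+2\eps A^{1-p}\nabla\Psi\cdot\nabla_xv_\xi+\eps^2A^{-p}\Delta_x(Av).
\]
This expression is antiperiodic in $\xi$. For small $\eps$ it is a smooth function of $(x,\eps)$ with values in $C(J)$.

For $(\Psi,v)=(\Phi_0,W)$ we have $\cN=O(\eps^2)$. Suppose that \eqref{sym} holds and that $\cN=\eps^j\cN_j+O(\eps^{j+1})$ for some $j\ge2$. Adding $\eps^jv_j$ to $v$ and $\eps^{j-1}\Phi_{j-1}$ to $\Psi$ changes $\cN$ by
\[
\eps^j\big(\mathcal Lv_j+|\nabla\Phi_0|^{-m}(\mathcal A\Phi_{j-1})W'\big)+O(\eps^{j+1}).
\]
Using \eqref{iso}, we solve $\mathcal Lv_j+z_jW'=-\cN_j$ at each $x$. Then we solve $\mathcal A\Phi_{j-1}=|\nabla\Phi_0|^mz_j$ with zero boundary values. Since $\cN_j(\iota x,-\xi)=\cN_j(x,\xi)$, uniqueness shows that $v_j$ has the same symmetry, and that $z_j$ and $\Phi_{j-1}$ are odd under $\iota$. So \eqref{sym} is preserved.

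After finitely many steps, $\cN=O(\eps^n)$. By \eqref{sym} we have $U\circ\iota=U$, so $U$ is a function on $E_\gamma$. Over $\partial B_1$ we have $\lambda\Psi=\pm\lambda\in\mathbb Z+\frac12$, so $U$ vanishes there. The remaining estimates follow from the formula for $U$.
\end{proof}

\subsection{A core with small error}

\begin{proposition}\label{core}
There is $c_1>0$ such that, for every $h\in(0,1)$, there is $M=M(h)$ with the following property. For each $(w,t)\in\cK$ there are $u_*\in W^{2,\infty}(B_4)$ and a $1$-Lipschitz function $\rho_*:\R^N\to[1/M,1]$ such that:

(i) $u_*=w$ for $|x|\ge1$, and $\rho_*\ge c_1$ for $|x|\ge\frac12$;

(ii) $\rho_*^\alpha|u_*|+\rho_*^{\alpha+1}|\nabla u_*|\le1$ in $B_4$;

(iii) $e_*:=\Delta u_*+g(u_*)$ is supported in $B_{1/4}$, $S(e_*,\rho_*)\le h$ and $D(e_*,\rho_*)\le h$.
\end{proposition}

\begin{proof}
We use small parameters $\eps,b,\gamma,R_1$, chosen in this order and independently of $w$. A subscript on a constant indicates an additional dependence.

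Given $\eps$, Lemma \ref{cap}(iii) provides $b$ and $A_b>0$ such that $\big||\nabla\Phi|-A_b\big|\le\eps A_b$ on $\partial B_1$. Choose $s_b\in(\frac12,1)$ such that $|\nabla\Phi|\le2A_b$ for $s_b\le|z|\le1$.

\smallskip
{\bf Step 1:} \emph{Definition of $u_*$.} Let $\hat w$ be the radial solution of $\Delta\hat w+g(\hat w)=0$ in $B_4\setminus\{0\}$ which equals $w$ for $|x|\ge1$. Let $R\in[R_1/2,R_1]$ be a zero given by Lemma \ref{ode}, where $R_1\le\frac18$. Define $\omega>0$ by
\[
R^{\alpha+1}|\hat w'(R)|=\omega^{\alpha+1}|W'(\tfrac12)| .
\]
Then $\omega\asymp R^{-\sigma}$, so that
\begin{equation}\label{adi}
R^d\omega^{m-1}\asymp1,\qquad\omega\to\infty\quad\text{as }R_1\to0 .
\end{equation}
Choose $\lambda\in\N+\frac12$ such that $|\lambda-\omega/A_b|\le2$ and $W'(\lambda)$ has the sign of $\hat w'(R)$. Let $U$ be given by Lemma \ref{wkb}, with $n\kappa\ge2$. Put $\Lambda=C_b\gamma^{\nu-1}\lambda$. By Lemma \ref{cap}(ii), we can take $C_b$ so large that $\Lambda\ge\omega$ and $\Lambda\ge\lambda|\nabla\Phi|$ in $E_\gamma$.

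For small $R_1$, the difference of normal derivatives $j=R^{\alpha+1}\hat w'(R)-\partial_rU$ on $\partial B_1$ satisfies
\[
|j|\le C\eps\omega^{\alpha+1},\qquad\|j\|_{C^2(\partial B_1)}\le C_b\omega^{\alpha+1}.
\]
Let $\chi:\R\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,\frac12]$ and $\chi=1$ on $[1,\infty)$. For $z\in\overline B_1$ set
\[
V(z)=\chi\big(\Lambda(\dist(z,\Sigma)-\gamma)\big)U(z)+j\Big(\frac z{|z|}\Big)(|z|-1)\big[1-\chi(\omega(1-|z|))\big].
\]
Define $u_*(x)=R^{-\alpha}V(x/R)$ for $|x|\le R$, and $u_*=\hat w$ for $|x|>R$. The values and the normal derivatives match on $\partial B_R$. So $u_*\in W^{2,\infty}(B_4)$, and $e_*$ is supported in $\overline B_R$.

Let $k(z)=\Lambda$ for $|z|\le s_b$, and $k(z)=\omega$ for $s_b<|z|\le1$. For small $R_1$,
\begin{equation}\label{Vb}
|V|\le Ck^\alpha,\qquad|\nabla V|\le Ck^{\alpha+1}.
\end{equation}
Moreover $\Delta V+g(V)=e_1+e_2+e_3$, where
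\begin{align*}
|e_1|&\le C_{b,\gamma}\,\omega^{\alpha+2-n},&\supp e_1&\subset\overline B_1,\\
|e_2|&\le C\Lambda^{\alpha+2},&\supp e_2&\subset\{\gamma\le\dist(z,\Sigma)\le\gamma+1/\Lambda\},\\
|e_3|&\le C\eps\,\omega^{\alpha+2},&\supp e_3&\subset\{1-1/\omega\le|z|\le1\}.
\end{align*}
These errors come from the expansion, from the cutoff at the rim, and from the second term of $V$, respectively.

\smallskip
{\bf Step 2:} \emph{Definition of $\rho_*$.} Let $\varrho(y)=c|y|^{1+\sigma}$ for $R<|y|\le4$, and $\varrho(y)=chR/k(y/R)$ for $|y|\le R$. Set
\[
\rho_*(x)=\min\Big\{1,\ \inf_{|y|\le4}\big(|x-y|+\varrho(y)\big)\Big\}.
\]
By \eqref{wb} and \eqref{Vb}, (ii) holds for a small constant $c$ independent of $h$. Assertion (i) is then clear.

\smallskip
{\bf Step 3:} \emph{The size of the error.} Let $\hat\rho(z)=\rho_*(Rz)/R$. For small $R_1$ we have $c'h/\Lambda\le\hat\rho\le ch/k$ in $\overline B_1$, and $\hat\rho\ge c'h/\omega$ on $\supp e_3$. By \eqref{SD}, $S(e_i,\hat\rho)\le h/3$ for $i=1,2,3$, provided that $c$ and $R_1$ are small.

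The $1/\Lambda$-neighbourhood of $\supp e_2$ has volume at most $C\gamma/\Lambda$. The $1/\omega$-neighbourhood of $\supp e_3$ has volume at most $C/\omega$. Hence \eqref{SD} gives
\[
D(e_1,\hat\rho)\le C_{h,b,\gamma}\,\omega^{m-2},\qquad D(e_2,\hat\rho)\le C_h\gamma\Lambda^{m-1},\qquad D(e_3,\hat\rho)\le C_h\eps^\kappa\omega^{m-1}.
\]
Scaling back and using \eqref{adi}, we obtain
\[
D(e_*,\rho_*)\le C_h\eps^\kappa+C_{h,b}\,\gamma^{1+(\nu-1)(m-1)}+C_{h,b,\gamma}\,\omega^{-1}.
\]
The exponent of $\gamma$ is positive, because $\nu>\frac{m-2}{m-1}$. Choosing $\eps$, then $\gamma$, and then $R_1$, we obtain (iii). With these choices $\rho_*$ has a positive lower bound $1/M$ which does not depend on $w$.
\end{proof}

\section{Construction of finite energy solutions}

\subsection{Replacing a pole by smaller poles}

\begin{lemma}\label{subst}
There are $h,\eta\in(0,1)$ and $C>0$ such that the following holds for $f\in\cF_\eta$. If $u$ has an $h$-pole of radius $1$ at the origin, there is $v\in X(B_3)$, with $\cE(v)\le C$, such that $u+v$ is an $h$-approximate solution in $B_4$ of weight at most $\frac12$.
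\end{lemma}

\begin{proof}
Let $0<\eta\le h$. Until $h$ is fixed, constants do not depend on $h$ or $\eta$. Up to a change of sign, $-\Delta u=f(x,u)+t\varphi$ and $|u-w|\le h$ in $B_4$, with $(w,t)\in\cK$. Then $|\Delta(u-w)|\le Ch$, and so $\|u-w\|_{C^1(\overline B_3)}\le Ch$.

Take $u_*,\rho_*,M$ from Proposition \ref{core}. Let $\chi$ be smooth, with $\chi=0$ in $B_1$ and $\chi=1$ outside $B_2$. Put
\[
u^\sharp=u_*+\chi(u-w),\qquad\rho=\min\{\rho_*,(3-|x|)^+\}.
\]
Then $u^\sharp=u$ outside $B_2$, and $\rho=\rho_*$ in $B_2$. The error $e=\Delta u^\sharp+f(x,u^\sharp)$ is the sum of three terms.

The first term is $e_*$, for which $S\le h$ and $D\le h$. The second is $(f(x,u_*)-g(u_*))\one_{B_1}$. It is bounded by $\eta(1+M^{\alpha p})$, so it also has $S\le h$ and $D\le h$ if $\eta$ is small in terms of $h$. The third is bounded by $Ch$ and supported in $\{1\le|x|\le2\}$, where $\rho\ge c_1$. By \eqref{SD} we conclude that
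\[
S(e,\rho)\le Ch,\qquad D(e,\rho)\le Ch^\kappa .
\]

For small $h$, Proposition \ref{clean} applies to $u^\sharp$ in $B_4$. For every $\ell\le\ell_0$ it gives an $h'$-approximate solution with
\[
\text{weight}\le C_4\ell^{-N(1-\kappa)}h^\kappa,\qquad h'\le C(h\ell^N)^{1-\kappa}(\ell+h)+C\eta .
\]
Define $\ell$ by $\ell^{N(1-\kappa)}=2C_4h^\kappa$. Then the weight is at most $\frac12$, and
\[
h'\le Ch(\ell+h)+C\eta .
\]
Since $\ell\to0$ as $h\to0$, we can fix $h$, and then $\eta$, so that $\ell\le\ell_0$ and $h'\le h$. The bound on $\cE(v)$ follows from \eqref{weight} and Proposition \ref{core}(ii).
\end{proof}

We fix $h$ and $\eta$ as in Lemma \ref{subst}. Decreasing $\eta$ if necessary, we also fix $\ell_1\le\ell_0$ such that the right-hand side of \eqref{acc} is at most $h$ when $\ell=\ell_1$ and $S\le1$.

\begin{proposition}\label{exact}
Let $f\in\cF_\eta$, and let $E\subset\Omega$ be compact. Let $u\in C^1(\Omega)$ be such that $e=\Delta u+f(x,u)$ is bounded and supported in $E$. Then, for all small $\rho_0>0$, there is $v\in X(E+B_{\rho_0})$ such that
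\[
-\Delta(u+v)=f(x,u+v)\quad\text{in }\mathcal D'(\Omega),\qquad\|v\|_{L^1}\le C'\rho_0^2,\qquad\cE(v)\le C'\rho_0^{-m}.
\]
The constant $C'$ and the threshold for $\rho_0$ depend only on $N,p,C_0,E,\Omega$ and on upper bounds for $\|e\|_\infty$ and for the $C^1$ norm of $u$ in a fixed neighbourhood of $E$.
\end{proposition}

\begin{proof}
Let $\rho=(\rho_0-\dist(\cdot,E))^+$. By \eqref{SD},
\[
S\le C'\rho_0^{\alpha+2},\qquad D\le C'\rho_0^{\kappa(\alpha+2)-m}.
\]
So \eqref{adapt} holds for small $\rho_0$. Proposition \ref{clean}, with $\ell=\ell_1$, gives an $h$-approximate solution $u_0$. The right-hand sides in \eqref{weight} are at most $C'\rho_0^{-m}$ and $C'\rho_0^2$.

Given an $h$-approximate solution $u_n$, we apply Lemma \ref{subst} to each of its poles, after the rescaling \eqref{resc}. The modifications have disjoint supports. At a pole of radius $r$, the modification has energy at most $Cr^d$ and $L^1$ norm at most $Cr^{N-\alpha}$. Their sum therefore converges in $X(E+B_{\rho_0})$, and it produces an $h$-approximate solution $u_{n+1}$.

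The weight is at least halved at each step. So is the sum $\sum r_j^{N-\alpha}$, because $N-\alpha>d$. Hence
\[
\cE(u_{n+1}-u_n)\le C'2^{-n}\rho_0^{-m},\qquad\|u_{n+1}-u_n\|_{L^1}\le C'2^{-n}\rho_0^2 .
\]
Thus $u_n-u$ converges in $X(E+B_{\rho_0})$ to a function $v$ with the stated bounds. By \eqref{f1}, $f(x,u_n)\to f(x,u+v)$ in $L^1_{loc}(\Omega)$. The $L^1$ norm of $\Delta u_n+f(x,u_n)$ is at most the weight of $u_n$, which tends to zero. Therefore $u+v$ solves the equation.
\end{proof}

\subsection{Proof of Theorem \ref{main} completed}
Our assumptions give $|f(x,t)-g(t)|\le\eta|t|^p+C_\eta$. After one rescaling \eqref{resc} of the whole problem, with $r$ small, we may thus assume that $f\in\cF_\eta$. Fix $\psi\in C_c^\infty(\Omega)$ and $\eps>0$.

\smallskip
{\bf Step 1:} \emph{Proof of (ii).} If $f(\cdot,0)=0$, then $\Delta\psi+f(x,\psi)$ is supported in $\supp\psi$. Proposition \ref{exact} gives a compactly supported finite energy solution whose $L^1$ distance to $\psi$ is less than $\eps$.

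\smallskip
{\bf Step 2:} \emph{Density of finite energy solutions.} Let $E\subset\Omega$ be a compact set containing $\supp\psi$. We have $\|\G[\one_{\Omega\setminus E}]\|_\infty\le C|\Omega\setminus E|^{2/N}$. If $|\Omega\setminus E|$ is small, the contraction principle in $L^\infty(\Omega)$ gives a solution of
\[
z=\G[\one_{\Omega\setminus E}f(\cdot,z)],\qquad\|z\|_{L^1}<\eps .
\]
Then $z\in H^1_0(\Omega)\cap L^\infty(\Omega)\cap C^1(\Omega)$. The error of $\psi+z$ is $\Delta\psi+\one_Ef(x,\psi+z)$, which is bounded and supported in $E$. Proposition \ref{exact} gives a finite energy solution $u_0$ with $\|u_0-\psi\|_{L^1}<2\eps$.

\smallskip
{\bf Step 3:} \emph{A local modification.} Let $u$ be a finite energy solution which is bounded near a point $x_0$. Then $u$ is $C^1$ near $x_0$. For small $r$, its rescaling $\tilde u$ satisfies $\|\tilde u\|_{C^1(B_2)}\le1$.

Fix $\zeta\in C_c^\infty(B_1)$ with $\|\zeta\|_{L^1}=2$. The error of $\tilde u+\zeta$ is supported in $\supp\zeta$ and is bounded uniformly in $r$. Apply Proposition \ref{exact} in $B_2$, with $\rho_0$ independent of $r$ and so small that $\|v\|_{L^1}\le1$. Then $\|\zeta+v\|_{L^1}\ge1$. Scaling back, we obtain a finite energy solution $u'$ such that
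\begin{equation}\label{mod}
u'=u\ \text{ outside }B(x_0,2r),\qquad\cE(u'-u)\le Cr^d,\qquad\|u'-u\|_\infty\ge cr^{-\alpha}.
\end{equation}

\smallskip
{\bf Step 4:} \emph{Proof of (i).} List the balls in $\Omega$ with rational centre and radius as $D_1,D_2,\dots$, each one infinitely often. Starting from $u_0$, we construct finite energy solutions $u_j$ and sets $E_j\subset D_j$ of positive measure such that $|u_j|>j$ on $E_j$ and
\[
\|u_j-u_{j-1}\|_{X(\Omega)}+\|u_j-u_{j-1}\|_{L^1}\le2^{-j}\eps,\qquad|\{u_j\ne u_{j-1}\}|\le2^{-j}|E_i|\quad\text{for }i<j .
\]
If $u_{j-1}$ is essentially unbounded in $D_j$, we take $u_j=u_{j-1}$. Otherwise we use \eqref{mod} in $D_j$, with $r$ small.

The limit $u$ is a finite energy solution, and $\|u-\psi\|_{L^1}<3\eps$. For each $j$ it coincides with $u_j$ on at least half of $E_j$. Hence $u$ is essentially unbounded in every ball. Since $C_c^\infty(\Omega)$ is dense in $L^1(\Omega)$, the theorem follows. \qed

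\section{General measure data}

In this section we only assume $p>\frac N{N-2}$. As no control of the energy is needed, a much simpler iteration suffices.

\begin{lemma}\label{L1}
There are $k\in(0,1)$ and $C>0$ with the following property. For all $u\in L^p(\Omega)$, $e\in L^1(\Omega)$ and $\eps>0$, there is $v\in W^{2,\infty}(\Omega)$ with compact support such that
\[
\|v\|_{L^p}^p\le C\|e\|_{L^1},\qquad\|v\|_{L^1}\le\eps,\qquad\|e+\Delta v+g(u+v)-g(u)\|_{L^1}\le k\|e\|_{L^1}.
\]
\end{lemma}

\begin{proof}
Let $F_0=\delta(1+|x|)^{-(N-2)p}$. Since $(N-2)p>N$, we have $\Gamma*F_0\le C\delta(1+|x|)^{2-N}$. So $0<(\Gamma*F_0)^p\le F_0$ for small $\delta$. Truncating $F_0$ at a large radius, we obtain a bounded radial function $F\ge0$ with compact support such that $w=\Gamma*F$ satisfies
\[
\|F-w^p\|_{L^1(\R^N)}=k_0\|F\|_{L^1(\R^N)},\qquad k_0<1 .
\]

Assume $e\not\equiv0$, and fix $\tilde e\in C_c(\Omega)$ close to $e$ in $L^1$. By Vitali's covering theorem, $\tilde e$ is the $L^1$ limit, as $R\to0$, of finite sums $e_R=\sum c_i\one_{D_i}$. Here the balls $D_i=B(x_i,R_i)\Subset\Omega$ are disjoint, $R_i\le R$, and $0<|c_i|\le\|\tilde e\|_\infty$.

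Define $r_i$ by $r_i^\beta\|F\|_{L^1}=|c_i||D_i|$. Since $0<\beta<N$, we have $r_i/R_i\to0$ uniformly as $R\to0$. Put
\[
w_i=r_i^{-\alpha}w\Big(\frac{\cdot-x_i}{r_i}\Big),\qquad v_i=c_i\,\Gamma*\one_{D_i}-\sgn(c_i)w_i,\qquad v_R=\sum_iv_i .
\]
By Newton's theorem, $v_i$ vanishes outside $D_i$ for small $R$. Moreover
\[
\|w_i\|^p_{L^p(\R^N)}=C|c_i||D_i|,\qquad\|\Gamma*\one_{D_i}\|_{L^p(\R^N)}^p=CR_i^{2p}|D_i|,\qquad\|v_i\|_{L^1}\le CR_i^2|c_i||D_i| .
\]
By H\"older's inequality, $\|g(v_i)+\sgn(c_i)w_i^p\|_{L^1(\R^N)}=O(R^2|D_i|)$. Summing over $i$, we obtain, as $R\to0$,
\[
\|e_R+\Delta v_R+g(v_R)\|_{L^1}\le k_0\|\tilde e\|_{L^1}+o(1),\qquad\|v_R\|_{L^p}^p\le C\|\tilde e\|_{L^1}+o(1),\qquad\|v_R\|_{L^1}\to0 .
\]
In particular $|v_R|\rightharpoonup0$ in $L^p$ and $|v_R|^{p-1}\rightharpoonup0$ in $L^{p'}$. Therefore
\[
\|g(u+v_R)-g(u)-g(v_R)\|_{L^1}\le C\int_\Omega\big(|u|^{p-1}|v_R|+|u||v_R|^{p-1}\big)dx\to0 .
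\]
The lemma follows with $k=(1+k_0)/2$.
\end{proof}

{\bf Proof of Theorem \ref{meas} completed.} Call a finite measure $\mu$ diffuse if $|\mu|$ vanishes on the sets of zero $C_{2,p'}$ capacity. We use the theorem of Baras and Pierre \cite{BP1} on the absorption problem: the equation $z=\G[\mu-g(z)]$ has a solution $z\in L^p(\Omega)$ if and only if $\mu$ is diffuse.

A weak solution $u$ of \eqref{P} solves the absorption problem with datum $\mu+2g(u)$. So this measure is diffuse, and hence so is $\mu$.

Conversely, let $\mu$ be diffuse and let $z$ solve the absorption problem. For $\psi\in C_c^\infty(\Omega)$, the function $u_0=z+\psi$ satisfies
\[
u_0=\G[g(u_0)+\mu-e_0],\qquad e_0=\Delta\psi+g(z)+g(u_0)\in L^1(\Omega).
\]
Repeated use of Lemma \ref{L1} gives functions $u_n=\G[g(u_n)+\mu-e_n]$ with
\[
\|e_n\|_{L^1}\le k^n\|e_0\|_{L^1},\qquad\|u_{n+1}-u_n\|_{L^p}^p\le Ck^n\|e_0\|_{L^1},\qquad\|u_{n+1}-u_n\|_{L^1}\le2^{-n-1}\eps .
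\]
They converge in $L^p(\Omega)$ to a weak solution $u$ of \eqref{P} with $\|u-z-\psi\|_{L^1}\le\eps$. As $\psi$ and $\eps$ are arbitrary, the weak solutions are dense in $L^1(\Omega)$. \qed

\end{document}
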